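\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tot}{\mathrm{Tot}\,}

\begin{document}

\title{On deformations of Poisson orbifolds}
\author{Claude}
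\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich's classification of star-products is extended to orbifolds. Let a finite group $G$ act faithfully on a smooth affine complex variety $X$. We show that the formal deformations of the algebra $\cO(X)\rtimes G$, twisted sectors included, are in one-to-one correspondence with the Poisson deformations of a smooth space $Y$ canonically attached to the action. Each of them is the endomorphism algebra of a quantized vector bundle on $Y$. The group, the dimension and the rank of the bracket are arbitrary, and $X/G$ need not admit a crepant resolution. As an application, the parameters of symplectic reflection algebras are shown to exist for every invariant Poisson structure.
\end{abstract}

\maketitle

\section{Introduction}

The formality theorem \cite{Ko1} turns the deformation theory of function algebras into classical geometry. Up to equivalence, the associative deformations of the algebra $\cO(X)$ of a smooth affine variety are the same thing as the formal Poisson structures on $X$. When a finite group $G$ acts on $X$, the role of functions on the quotient orbifold is taken over by the skew group algebra $A=\cO(X)\rtimes G$, and this algebra has deformations that do not come from invariant Poisson brackets. The oldest example is Wigner's oscillator \cite{Wi},
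\begin{equation}\label{Wigner}
[x^1,x^2]=\hbar+c\,\vartheta\,,\qquad \vartheta x^i=-x^i\vartheta\,,\qquad \vartheta^2=1\,.
\end{equation}
Here $\hbar$ is the usual quantization parameter, while $c$ belongs to a `twisted sector' supported at the fixed point of the reflection $\vartheta$.

In higher spin gravity, parameters of the second kind are responsible for the interactions. Sharapov and Skvortsov \cite{SS} produce the corresponding $A_\infty$-deformations from central cocycles in a resolution of the algebra. Their method gives explicit families, but it does not tell what all the deformations are. In a later paper with Sukhanov \cite{SSS} they state the quantization of a general Poisson orbifold as an unsolved problem, and ask whether it has a uniform solution or must be treated case by case.

Many cases are indeed known. Twisted deformations have been constructed for Kleinian singularities \cite{CBH}, constant symplectic brackets \cite{EG}, various linear brackets \cite{HOT}, \cite{SW}, cotangent bundles \cite{E}, symmetric powers of certain symplectic surfaces \cite{EO}, and symplectic $\mathbb{Z}_2$-orbifolds \cite{HT2}. General conjectures were put forward in \cite{DE} for symplectic orbifolds and in \cite{HT1} for Poisson ones. When $X/G$ has a resolution that is derived equivalent to $A$, one can also compare deformations on the two sides \cite{Ke}, \cite{Kar}, \cite{BW}, \cite{Kaw1}, \cite{Kaw2}. Starting from dimension four, however, such resolutions rarely exist, even for volume preserving actions.

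In this paper the problem is solved for all faithful actions on smooth affine complex varieties. We attach to the action a smooth space $Y$ and a vector bundle $P$ on it. If $G$ preserves a volume form, $Y$ is an ordinary variety; in general it is a stack with cyclic stabilizers. Our main result, Theorem \ref{main}, reads as follows.

\smallskip
{\it The formal deformations of $\cO(X)\rtimes G$ are in natural bijection with the pairs consisting of a flat deformation of $Y$ and a Poisson bracket on it that vanishes on the special fibre. The algebra corresponding to a pair is obtained by quantizing it, lifting $P$ to the quantization, and taking endomorphisms.}
\smallskip

Thus the twisted parameters become the moduli of a commutative space, and the only equation left is the Jacobi identity on the deformed space. We work in the algebraic category; $C^\infty$-orbifolds are not considered.

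The proof rests on three observations. First, deformations of $A$ do not feel the strata of codimension four or more, so these can be discarded. Second, only the group elements acting with unit determinant give twisted sectors, and these are precisely the elements that still have fixed points on the punctured canonical bundle of $X$. Third, the singularities that remain on that bundle have transversal dimension at most three, where the theorem of Bridgeland, King and Reid \cite{BKR} supplies a canonical crepant resolution. This leads to the space $Y$ of Sec. 3. In Sec. 4 we compare the Hochschild complexes of $A$ and $Y$ by means of Keller's triangular algebra \cite{Ke}, and in Sec. 5 we apply the formality theorem to $Y$. Two of these ideas are familiar from symplectic geometry. Namikawa discards the strata of codimension four when studying Poisson deformations of symplectic singularities \cite{Na}, and quantized resolutions and bundles on them were used to study symplectic reflection algebras in \cite{BK}, \cite{Bo}, \cite{Lo}.

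Sec. 6 contains applications. The main one, Theorem \ref{Dunkl}, says that the deformation (\ref{Wigner}) has a counterpart on every Poisson orbifold, however degenerate the bracket may be.

\section{Orbifold algebras and their deformations}

The ground field is $\CC$. By a {\it parameter algebra} we mean a complete local Noetherian $\CC$-algebra $(R,\fm)$ with residue field $\CC$, for example $\CC[[\hbar]]$. For a differential graded Lie algebra (DGLA) $L$ we write $\cM_R(L)$ for the set of Maurer--Cartan (MC) elements of $L\hat\otimes\fm$ modulo the gauge group $\exp(L^0\hat\otimes\fm)$.

Given an associative algebra $A$ and a bimodule $M$, let $C^\bullet(A,M)$ be the Hochschild complex and $HH^\bullet(A,M)$ its cohomology. The Gerstenhaber bracket makes $C(A)=C^\bullet(A,A)[1]$ into a DGLA, and $\cM_R(C(A))$ is the set of equivalence classes of deformations of $A$ over $R$.

Let us call a morphism of DGLAs $f:L\to L'$ {\it admissible} if $H^0(f)$ is surjective, $H^1(f)$ is bijective and $H^2(f)$ is injective. We need the following standard variant of the Goldman--Millson theorem \cite{GM}.

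\begin{lemma}\label{GM}
An admissible morphism induces a bijection $\cM_R(L)\to\cM_R(L')$ for every parameter algebra $R$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is surjective with kernel $I$. Then $H^1(I)=H^2(I)=0$. If a lift of an MC element of $L'$ solves the MC equation modulo $\fm^j$, the error is a $2$-cocycle of $I\otimes\fm^j/\fm^{j+1}$, so the lift can be corrected to a solution modulo $\fm^{j+1}$. If two MC elements of $L$ have equivalent images, we may assume that the images are equal, since gauge transformations lift. If the two elements agree modulo $\fm^j$, their difference is a $1$-cocycle of $I\otimes\fm^j/\fm^{j+1}$, which is removed by an element of $\exp(I^0\hat\otimes\fm^j)$. Both processes converge.

In general, let $\tilde L$ consist of the pairs $(x,y)\in L\oplus L'[s,ds]$ with $y|_{s=0}=f(x)$. The maps $(x,y)\mapsto x$ and $(x,y)\mapsto y|_{s=1}$ are surjective. The first is a quasi-isomorphism with the section $x\mapsto(x,f(x))$, and the composition of this section with the second is $f$. Hence both maps are covered by the case already treated.
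\end{proof}

From now on $X$ is a smooth connected affine variety of dimension $n$, $G$ is a finite group acting faithfully on $X$, and
$$
A=\cO(X)\rtimes G\,.
$$
The center of $A$ is $\cO(X)^G$. Recall how the Hochschild cohomology of $A$ is computed \cite{GK}, \cite{NPPT}. Let $\gamma$ be an automorphism of finite order of a smooth affine variety $W$, and let $B=\cO(W)$. The Koszul resolution gives
\begin{equation}\label{twHKR}
HH^q(B,B\gamma)=\bigoplus_F\Gamma\big(F,\Lambda^{q-r}T_F\otimes\Lambda^rN_F\big)\,,
\end{equation}
where $F$ runs over the components of the fixed locus $W^\gamma$, $N_F$ is the normal bundle, and $r$ is its rank. The automorphism $\gamma$ acts on each summand by a scalar, and this scalar is $1$ only if $\det(\gamma|T_wW)=1$ for $w\in F$.

Let $\cS$ be the set of pairs $(g,\Sigma)$, where $g\in G$ and $\Sigma$ is a component of $X^g$ of codimension two along which $g$ has unit determinant. Since $HH^\bullet(A,A)=HH^\bullet(\cO(X),A)^G$, we get
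\begin{equation}\label{HH2}
HH^2(A,A)=\Big(\Gamma(X,\Lambda^2T_X)\oplus\bigoplus_{(g,\Sigma)\in\cS}\Gamma(\Sigma,\Lambda^2N_\Sigma)\Big)^G\,.
\end{equation}
Explicitly, restrict a cocycle $\phi$ to functions and write $\phi(a,b)-\phi(b,a)=\sum_g\phi_g(a,b)g$. The {\it untwisted component} of $\phi$ is the bivector $\phi_1$. Its {\it twisted component} at $(g,\Sigma)$ is given by $\phi_g(a,b)|_\Sigma$ for $a$ and $b$ vanishing on $\Sigma$.

\section{Resolution of an orbifold}

For $x\in X$, let $H_x$ be the group of elements of $G$ that fix $x$ and act on $T_xX$ with unit determinant. Let $r(x)$ be the codimension of the subspace of $H_x$-invariants in $T_xX$. Put
$$
Z=\{x\in X\;|\;r(x)\geq4\}\,,\qquad U=X\setminus Z\,.
$$
The set $Z$ is the union of those components of the fixed loci $X^H$, $H\subset G$, that have codimension at least four and along which $H$ acts with unit determinant. So $Z$ is closed, $G$-stable and of codimension at least four.

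Let $\tilde X$ be the total space of the canonical bundle $\omega_X$ with the zero section removed, and let $\tilde U$ be its part over $U$. The smooth affine variety $\tilde X$ carries an action of $G\times\CC^\times$. The exterior derivative of the tautological $n$-form is a $G$-invariant volume form on $\tilde X$ of $\CC^\times$-weight one. The stabilizer in $G$ of a point over $x$ is $H_x$, and the tangent space at this point is the sum of $T_xX$ and a trivial representation.

A {\it $G$-cluster} is a $G$-stable finite subscheme whose functions form the regular representation of $G$. We define $\tilde Y$ to be the closure of the set of free orbits in the Hilbert scheme of $G$-clusters in $\tilde U$. It is projective over $\tilde U/G$. The functions on the universal cluster form a $\CC^\times$-equivariant vector bundle $\tilde P$ of rank $|G|$ on $\tilde Y$, acted on by the graded algebra
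$$
\tilde A=\cO(\tilde X)\rtimes G\,,\qquad \tilde A_0=A\,.
$$
For an affine open set $V\subset U/G$, the subscript $V$ will indicate restriction to $V$.

\begin{proposition}\label{McKay}
The variety $\tilde Y$ is a crepant resolution of $\tilde U/G$. For every affine open $V\subset U/G$ the functor
$$
\Phi:D^b(\mathrm{coh}\,\tilde Y_V)\to D^b(\mathrm{mod}\,\tilde A_V)\,,\qquad \Phi(F)=R\Gamma(\tilde Y_V,\tilde P\otimes F)\,,
$$
is an equivalence.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{BKR}, both statements hold for a faithful action on a smooth quasi-projective variety, provided that the stabilizers act with unit determinant and that the fibre square of $\tilde Y$ over the quotient has dimension at most $\dim\tilde Y+1=n+2$. Only the last condition needs to be checked.

Consider a point of $\tilde U/G$ lying over $x\in U$ with $r=r(x)>0$. Let $N$ be the invariant complement to $(T_xX)^{H_x}$ in $T_xX$, so that $H_x\subset SL(N)$ and $\dim N=r\leq3$. A cluster over this point is induced from an $H_x$-cluster supported at one point. After linearizing the action formally, such a cluster lies in $N$, because invariant functions are constant on it. By \cite[Theorem 1.2]{BKR}, the Hilbert scheme of $H_x$-clusters in $N$ is irreducible of dimension $r$. Hence the fibre of $\tilde Y$ has dimension at most $r-1$. The points with a given $r$ form a set of dimension at most $n+1-r$. Over this set the fibre square has dimension at most
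$$
(n+1-r)+2(r-1)\leq n+2\,.
$$
Over the points with $r=0$ it has dimension $n+1$.
\end{proof}

We now define
$$
Y=[\tilde Y/\CC^\times]\,.
$$
This stack maps to $U/G$, and the map is an isomorphism over the locus of free orbits. The bundle $\tilde P$ descends to a bundle $P$ on $Y$ with an action of $A$. We set $\cE=\mathcal{E}nd_{\cO_Y}(P)$. For the idempotent $e=|G|^{-1}\sum_g g$ we have $eP=\cO_Y$.

\begin{remark}\label{linear}
Suppose that $G$ multiplies some volume form of $X$ by a character, as every linear action does, and let $G_0$ be the kernel of this character. Then $\tilde X=X\times\CC^\times$ and $Y=[Y_0/(G/G_0)]$, where the smooth variety $Y_0$ is the closure of the free orbits in the Hilbert scheme of $G_0$-clusters in $U$. In particular, $Y=Y_0$ if the volume form is invariant.
\end{remark}

By a {\it chart} we mean an \'etale map $W\to Y$ from an affine scheme. For a chart we always write
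$$
B=\cO(W)\,,\qquad M=P(W)\,,\qquad M^\vee=\Hom_B(M,B)\,.
$$
Thus $M$ is an $(A,B)$-bimodule, finitely generated and projective over $B$. The next statement collects the properties of $(Y,P)$ used in the classification.

\begin{proposition}\label{Y}
\begin{enumerate}
\item[(i)] $Y$ is a smooth separated Deligne--Mumford stack. It is covered by open substacks $[W/\mu_m]$, where $m=|G|$ and $W$ is smooth and affine. If $\gamma\in\mu_m$, $\gamma\neq1$, fixes $w\in W$, then $\det(\gamma|T_wW)\neq1$.
\item[(ii)] $H^0(Y,\cE)=A$ and $H^1(Y,\cE)=H^2(Y,\cE)=0$. If $Z$ is empty, all the higher cohomology of $\cE$ vanishes. Moreover, $H^0(Y,\cO_Y)=\cO(X)^G$ and $H^1(Y,\cO_Y)=H^2(Y,\cO_Y)=0$.
\item[(iii)] If a chart $W$ maps to some $Y_V$, the pairing of $P^\vee$ with $P$ gives a quasi-isomorphism of $B$-bimodules
$$
M^\vee\otimes^L_AM\simeq\cO(W\times_YW)\,.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
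(i) The bundle $\omega_X^m$ descends to $X/G$. A trivialization of the descended bundle over $V$ gives an invertible function $u$ of weight $m$ on $\tilde Y_V$. Hence $Y_V=[u^{-1}(1)/\mu_m]$, where $u^{-1}(1)$ is smooth and quasi-projective, and so is covered by $\mu_m$-stable affine open sets. This proves the first two claims. By crepancy, the volume form of $\tilde X$ induces a nowhere vanishing top form of weight one on $\tilde Y$. An element $\gamma\in\CC^\times$ fixing $w$ therefore acts on $T_w\tilde Y=T_wW\oplus\mathrm{Lie}\,\CC^\times$ with determinant $\gamma$.

(ii) The left adjoint of $\Phi$ is $\tilde P^\vee\otimes^L_{\tilde A_V}-$. By Proposition \ref{McKay}, the unit and the counit of this adjunction are isomorphisms. The unit, evaluated on $\tilde A_V$, gives $\tilde A_V\simeq R\Gamma(\tilde Y_V,\tilde P\otimes\tilde P^\vee)$. In weight zero we get $A_V\simeq R\Gamma(Y_V,\cE)$. Since $A$ is a sum of $|G|$ copies of $\cO(X)$ as an $\cO(X)^G$-module, it follows that
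$$
H^i(Y,\cE)=H^i(U,\cO_U)\otimes\CC G\,.
$$
As $X$ is smooth and $Z$ has codimension at least four, the local cohomology $H^j_Z(X,\cO_X)$ vanishes for $j\leq3$. Since $X$ is affine, $H^0(U,\cO_U)=\cO(X)$ and $H^1(U,\cO_U)=H^2(U,\cO_U)=0$. The statements about $\cO_Y$ follow from $\cO_Y=e\cE e$.

(iii) The counit $\tilde P^\vee\otimes^L_{\tilde A_V}\Phi(F)\to F$ is a quasi-isomorphism for coherent $F$. Both sides commute with filtered colimits of sheaves, so the same is true for quasi-coherent $F$. Take $F=j_*\cO_{\tilde W}$, where $\tilde W=W\times_Y\tilde Y$ and $j:\tilde W\to\tilde Y_V$ is the projection. The scheme $\tilde W$ is affine, so $\Phi(F)=\Gamma(\tilde W,j^*\tilde P)$. This is a graded $\tilde A_V$-module whose weight zero part is $M$. The homogeneous components of $\cO(\tilde X_V)$ are the powers of an invertible module. Therefore $\tilde A_V$ is flat over $A$, and every graded module is induced from its weight zero part. Thus $\Phi(F)=\tilde A_V\otimes^L_AM$, and the counit becomes
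$$
\tilde P^\vee\otimes^L_AM\simeq j_*\cO_{\tilde W}\,.
$$
It remains to take the sections of weight zero over $\tilde W$.
\end{proof}

\section{Transferring deformations}

Fix a surjective chart $W_0\to Y$ and let $W_p$ be its $(p+1)$-fold fibre power over $Y$. All the $W_p$ are affine, so the \v{C}ech complex of $W_\bullet$ computes the cohomology of quasi-coherent sheaves on $Y$. For a presheaf of DGLAs $\mathfrak g$ on the category of charts, let $\Tot\mathfrak g$ be the Thom--Whitney totalization of the semicosimplicial DGLA $\mathfrak g(W_\bullet)$, see \cite{FMM}. This is a DGLA, and as a complex it is naturally quasi-isomorphic to the total \v{C}ech complex of $\mathfrak g$. For a constant presheaf the \v{C}ech differentials are alternately zero and the identity, so the projection $\Tot\mathfrak g\to\mathfrak g(W_0)$ is a quasi-isomorphism.

Let $\cT$ and $\cD$ denote the sheaves of polyvector fields and polydifferential operators on $Y$. They are graded as DGLAs, with functions in degree $-1$. By the Hochschild--Kostant--Rosenberg (HKR) theorem, the maps $\cT(W)\to\cD(W)\subset C(B)$ are quasi-isomorphisms of complexes \cite{VdB}.

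To compare $C(A)$ with $\Tot\cD$, we use a polydifferential version of a construction of Keller \cite{Ke}. For each chart consider the triangular algebra
$$
\begin{pmatrix}A&M\\0&B\end{pmatrix}\,.
$$
Its Hochschild cochains relative to the two diagonal idempotents have three kinds of components:
$$
A^{\otimes p}\to A\,,\qquad A^{\otimes p}\otimes M\otimes B^{\otimes q}\to M\,,\qquad B^{\otimes q}\to B\,.
$$
Let $\cL(W)$ consist of the cochains that, for fixed arguments from $A$, are polydifferential operators in the arguments from $M$ and $B$. It contains the product and is closed under insertion of cochains, so it is a DGLA. Polydifferential operators extend uniquely along \'etale maps, which makes $\cL$ a presheaf of DGLAs. As a graded space,
$$
\cL=C(A)\oplus\cK\oplus\cD\,,
$$
where $\cK$ is formed by the components of the second kind, placed in degree $p+q$. The projections onto the outer summands give morphisms of DGLAs
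\begin{equation}\label{roof}
C(A)\stackrel{\alpha}{\longleftarrow}\Tot\cL\stackrel{\beta}{\longrightarrow}\Tot\cD\,,
\end{equation}
where $\alpha$ includes the projection $\Tot C(A)\to C(A)$. Up to signs, the off-diagonal parts of the differential of $\cL$ are the natural map $C^\bullet(A,A)\to C^\bullet(A,\cE(W))\subset\cK(W)$ and the map
$$
\sigma:\cD\to\cK\,,\qquad(\sigma\psi)(v,b_1,\ldots,b_q)=v\,\psi(b_1,\ldots,b_q)\,,\qquad v\in M\,.
$$

\begin{lemma}\label{K}
The inclusion $C^\bullet(A,\cE(W))\subset\cK(W)$ is a quasi-isomorphism, and
$$
H^q(\cK(W))=HH^q(A,\cE(W))=\Ext^q_{A\otimes B}(M,M)\,.
$$
As $W$ varies, these spaces form a coherent sheaf $\cH^q$ on $Y$.
\end{lemma}

\begin{proof}
Consider the complex of polydifferential maps $M\otimes B^{\otimes\bullet}\to M$ with the bar differential. Its zeroth cohomology is $\End_B(M)=\cE(W)$. To see that the higher cohomology vanishes, we may replace the first copy of $M$ by $B$, since $M$ is a summand of a free module of finite rank. Then $\psi\mapsto\psi(1,-,\ldots,-)$ is a contracting homotopy in positive degrees. Applying the exact functors $\Hom(A^{\otimes p},-)$, we obtain the first claim. The same argument works for arbitrary multilinear maps in place of polydifferential ones, and those form the standard complex for $\Ext_{A\otimes B}(M,M)$.

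The algebra $A\otimes A^{op}$ is Noetherian, so $A$ has a resolution by free bimodules of finite rank. Hence $HH^\bullet(A,\cE(W))$ is computed by the sections over $W$ of a complex of finite sums of copies of $\cE$, with $\cO_Y$-linear differentials.
\end{proof}

\begin{lemma}\label{sigma}
The map $\sigma$ induces an isomorphism on the cohomology of the total \v{C}ech complexes.
\end{lemma}

\begin{proof}
On cohomology presheaves $\sigma$ induces $\cO_Y$-linear maps $\Lambda^qT_Y\to\cH^q$. By the spectral sequence of a double complex, it suffices to show that each of them is injective and that its cokernel has no cohomology on $Y$.

Take an open substack $[W/\mu_m]\subset Y_V$ as in Proposition \ref{Y}(i). Then $W\times_YW$ is the disjoint union of the graphs of the elements of $\mu_m$. The functor $M\otimes_B-$ from $B$-bimodules to $(A,B)$-bimodules has the derived left adjoint $M^\vee\otimes_A^L-$. Using Proposition \ref{Y}(iii), we find
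\begin{equation}\label{sectors}
\cH^q(W)=\Ext^q_{B\otimes B}(M^\vee\otimes^L_AM,B)=\bigoplus_{\gamma\in\mu_m}HH^q(B,B\gamma)\,.
\end{equation}
These identifications are natural in the chart, hence $\mu_m$-equivariant.

The map $\sigma:\Ext^q_{B\otimes B}(B,B)\to\Ext^q_{A\otimes B}(M,M)$ is the one induced by the functor $M\otimes_B-$. Under the adjunction it becomes composition with the evaluation $M^\vee\otimes^L_AM\to B$, that is, with the restriction of functions from $W\times_YW$ to the diagonal. So $\sigma$ is the inclusion of the summand $\gamma=1$ of (\ref{sectors}). By (\ref{twHKR}) and Proposition \ref{Y}(i), a summand with $\gamma\neq1$ has no nonzero $\gamma$-invariant vectors. Thus the cokernel of $\sigma$ has no $\mu_m$-invariant sections over $W$, and its direct image on the coarse moduli space of $Y$ is zero. In characteristic zero this direct image is exact on quasi-coherent sheaves and preserves their cohomology. The lemma follows.
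\end{proof}

\begin{theorem}\label{transfer}
In the diagram (\ref{roof}), $\alpha$ is a quasi-isomorphism. The map $H^i(\beta)$ is bijective for $i\leq1$ and injective for $i=2$, so $\beta$ is admissible. If $Z$ is empty, in particular if $n\leq3$, then $\beta$ is a quasi-isomorphism.
\end{theorem}

\begin{proof}
The kernel of $\cL\to C(A)$ is the cone of $\sigma$. Its \v{C}ech complex is acyclic by Lemma \ref{sigma}, which proves the first claim.

By Lemma \ref{K}, the kernel of $\cL\to\cD$ is quasi-isomorphic to the cone of $C^\bullet(A,A)\to C^\bullet(A,\cE)$. Its \v{C}ech complex is therefore quasi-isomorphic to $C^\bullet(A,Q)$, where $Q$ is the complex of $A$-bimodules
$$
A\to\cE(W_0)\to\cE(W_1)\to\cdots
$$
with $A$ in degree $-1$. By Proposition \ref{Y}(ii), $H^i(Q)=0$ for $i\leq2$, and for all $i$ if $Z$ is empty. The spectral sequence with $E_2^{p,i}=HH^p(A,H^i(Q))$ shows that $C^\bullet(A,Q)$ has no cohomology in the same range. The long exact sequence gives the claims about $\beta$.
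\end{proof}

\section{Interpretation via Poisson geometry}

We shall use two known results. The first is the global form of Kontsevich's theorem, developed in \cite{Ko2}, \cite{Ye}, \cite{VdB}. We need the version of Calaque and Van den Bergh, which is proved for ringed sites and so applies to the \'etale site of a smooth Deligne--Mumford stack.

\begin{theorem}[\cite{CVdB}]\label{formality}
The sheaves of DGLAs $\cT$ and $\cD$ are connected by a chain of quasi-isomorphisms. The induced map in the derived category of sheaves is the HKR map composed with contraction by the square root of the Todd class.
\end{theorem}

The derived global sections of a sheaf of DGLAs form a DGLA, which is invariant under quasi-isomorphisms \cite{Hi2}, \cite[App. B]{VdB}. For $\cT$ and $\cD$, whose terms are quasi-coherent, they are computed by $\mathrm{Tot}$. Hence the DGLAs $\Tot\cT$ and $\Tot\cD$ are quasi-isomorphic, compatibly with restriction to charts. Multiplication of $\Lambda^qT_Y$ by $\lambda^{q-1}$, $\lambda\in\CC^\times$, is an automorphism of $\cT$. We use it to normalize the correspondence so that, to first order, the commutator of a star-product equals the Poisson bracket.

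The second result is Hinich's descent theorem.

\begin{theorem}[{\cite[Sec. 4]{Hi1}, see also \cite{FMM}}]\label{descent}
Let $\mathfrak g$ be concentrated in non-negative degrees and let $R$ be Artinian. The groupoid of MC elements of $\Tot\mathfrak g$ over $R$ is naturally equivalent to the groupoid of descent data. A descent datum consists of an MC element of $\mathfrak g(W_0)$ and a gauge transformation between its two pullbacks to $W_1$ that satisfies the cocycle condition on $W_2$.
\end{theorem}

Gauge transformations lift along $R/\fm^{j+1}\to R/\fm^j$ in both groupoids. Therefore the equivalence passes to the limit and holds for all parameter algebras.

A {\it Poisson deformation} of $Y$ over $R$ is a flat formal deformation $\cO_R$ of the sheaf of commutative algebras $\cO_Y$, together with an $R$-bilinear Poisson bracket on $\cO_R$ that vanishes modulo $\fm$. Two Poisson deformations are equivalent if they are related by a Poisson isomorphism that reduces to the identity modulo $\fm$.

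Let $\cT^+$, $\cD^+$ and $\cL^+$ be the non-negatively graded parts of our DGLAs. The corresponding quotients are $\cO_Y[1]$, $\cO_Y[1]$ and $(A\oplus\cO_Y)[1]$. By Proposition \ref{Y}(ii), their \v{C}ech complexes have no cohomology in degrees $0$ and $1$. Hence the inclusions
\begin{equation}\label{plus}
\Tot\cT^+\subset\Tot\cT\,,\qquad\Tot\cD^+\subset\Tot\cD\,,\qquad\Tot\cL^+\subset\Tot\cL
\end{equation}
are admissible.

Every flat deformation of the smooth affine scheme $W_0$ is trivial, and the automorphisms of a trivial deformation are the exponentials of vector fields. So the descent data for $\cT^+$ are exactly the Poisson deformations of $Y$. A descent datum for $\cD^+$ is a sheaf of associative algebras deforming $\cO_Y$, given by a differential star-product on $W_0$ and a differential gluing map. By Lemma \ref{GM} and the two theorems above, each Poisson deformation $\cO_R$ determines such a sheaf up to equivalence. We denote it by $\cO_R^\star$ and call it the {\it Kontsevich quantization} of $\cO_R$.

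We can now state and prove the main result.

\begin{theorem}\label{main}
Let a finite group $G$ act faithfully on a smooth connected affine variety $X$, and let $(Y,P)$ be as in Sec. 3. For every parameter algebra $R$ there is a bijection, natural in $R$, between the equivalence classes of Poisson deformations of $Y$ over $R$ and the equivalence classes of associative deformations of $A=\cO(X)\rtimes G$ over $R$. It takes $\cO_R$ to
\begin{equation}\label{AR}
A_R=\End_{\cO_R^\star}(P_R)\,,
\end{equation}
where $P_R$ is a locally free right $\cO^\star_R$-module deforming $P$. Such a module exists and is unique up to isomorphism.
\end{theorem}

\begin{proof}
Lemma \ref{GM}, applied to (\ref{plus}) and to Theorems \ref{formality} and \ref{transfer}, gives natural bijections
$$
\cM_R(\Tot\cT^+)\simeq\cM_R(\Tot\cD^+)\simeq\cM_R(\Tot\cL^+)\simeq\cM_R(C(A))\,.
$$
The first set classifies the Poisson deformations of $Y$, and the last one the deformations of $A$.

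It remains to prove (\ref{AR}). By Theorem \ref{descent}, an element of $\cM_R(\Tot\cL^+)$ is represented by a descent datum. This consists of deformations $A_R$ and $B_R$ of the algebras $A$ and $\cO(W_0)$, a deformation of $P(W_0)$ to an $(A_R,B_R)$-bimodule, and gluing maps for all three. The presheaf $C(A)$ is constant, so the cocycle condition for the gluing map $\varphi$ of $A_R$ reads $\varphi^2=\varphi$, and $\varphi=1$. We thus obtain the algebra $A_R$, the sheaf $\cO^\star_R$ that corresponds to it, and a sheaf of $(A_R,\cO^\star_R)$-bimodules $P_R$ deforming $P$. Local bases of $P$ lift to local bases of $P_R$ over $\cO_R^\star$.

Filter $\End_{\cO^\star_R}(P_R)$ by the order of vanishing in $\fm$. This filtration is complete and separated, and its $j$-th graded piece embeds into
$$
H^0(Y,\cE)\otimes\fm^j/\fm^{j+1}=A\otimes\fm^j/\fm^{j+1}\,.
$$
The action map $A_R\to\End_{\cO^\star_R}(P_R)$, followed by these embeddings, is the identity on graded pieces. Hence it is an isomorphism.

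Finally, suppose that two deformations of $P$ over $\cO_R^\star$ are identified modulo $\fm^j$. The obstruction to lifting the identification one step further lies in $H^1(Y,\cE)\otimes\fm^j/\fm^{j+1}=0$. This proves uniqueness.
\end{proof}

For trivial $G$ we have $Y=X$, and the theorem reduces to that of Kontsevich. For $R=\CC[\varepsilon]/\varepsilon^2$ it gives
$$
HH^2(A,A)\simeq H^0(Y,\Lambda^2T_Y)\oplus H^1(Y,T_Y)\,.
$$
By naturality, a class on the left can be quantized if and only if the corresponding first-order Poisson deformation of $Y$ extends to all orders. The next statement explains what the two summands do.

\begin{proposition}\label{props}
Let $A_R$ correspond to $\cO_R$ under Theorem \ref{main}.
\begin{enumerate}
\item[(i)] Let $R=\CC[[\hbar]]$, and let the bracket of $\cO_R$ be $\hbar\pi_Y$ modulo $\hbar^2$. Over the locus of free orbits, $\pi_Y$ coincides with the untwisted component of the first-order term of $A_R$.
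\item[(ii)] If the bracket of $\cO_R$ is zero, then $A_R$ is a finite module over its center, and the center is a flat deformation of $\cO(X)^G$. If in addition $R=\CC[\varepsilon]/\varepsilon^2$, then $\cO_R^\star\simeq\cO_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Lift $e$ to an idempotent $e_R\in A_R$. The module $e_RP_R$ deforms $\cO_Y$, and the section $1$ lifts to it because $H^1(Y,\cO_Y)=0$. Hence $e_RP_R\simeq\cO^\star_R$ and $e_RA_Re_R\simeq H^0(Y,\cO^\star_R)$.

Let $\phi$ be the first-order term of $A_R$ and let $a,b\in\cO(X)^G$. Since $a$ and $b$ are central in $A$, the element $\phi(a,b)-\phi(b,a)$ is central too, so it equals its untwisted part $\phi_1(a,b)$. For the same reason $e_Ra(1-e_R)$ and $(1-e_R)ae_R$ vanish modulo $\hbar$, and similarly for $b$. Therefore $[e_Rae_R,e_Rbe_R]=\hbar\phi_1(a,b)e$ modulo $\hbar^2$. Thus $\pi_Y$ and $\phi_1$ agree on invariant functions, which provide local coordinates on the free locus.

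(ii) The quantization of the zero bracket on $W_0$ is the trivial deformation, so $\cO^\star_R$ is commutative. The algebra $H^0(Y,\cO_R^\star)$ is then central in (\ref{AR}). It is a flat deformation of $\cO(X)^G$, since $H^1(Y,\cO_Y)=0$. It exhausts the center, because the leading term of any central element is central in $A$. Generators of $A$ over $\cO(X)^G$ lift to generators of $A_R$ by completeness. For the last claim, note that in Theorem \ref{formality} the Todd correction to a class from $H^1(Y,T_Y)$ lies in $H^2(Y,\cO_Y)=0$.
\end{proof}

\begin{remark}
The bracket of a Poisson deformation can be multiplied by any $s\in\CC$ without changing the underlying deformation of $Y$. Hence every deformation of $A$ is the member $s=1$ of a family whose member $s=0$ is finite over its center. This is familiar for symplectic reflection algebras \cite{EG}, and we see that it holds for all deformations of all affine orbifolds $X/G$.
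\end{remark}

\section{Examples of deformations}

We first construct the analogs of (\ref{Wigner}) for an arbitrary Poisson orbifold, and then spell out the results in a few concrete cases.

\subsection{Reflection parameters for an arbitrary bracket}

Let $\pi$ be an invariant bivector on $X$. For $(g,\Sigma)\in\cS$, denote by $\pi_\Sigma$ its image in $\Gamma(\Sigma,\Lambda^2N_\Sigma)$. Let $\mathcal C$ be the space of $G$-invariant functions $c:\cS\to\CC$. By (\ref{HH2}), each $c\in\mathcal C$ defines a purely twisted class
\begin{equation}\label{pic}
\pi_c=\sum_{(g,\Sigma)\in\cS}c(g,\Sigma)\,\pi_\Sigma\,g\;\in\;HH^2(A,A)\,.
\end{equation}
For a constant symplectic $\pi$, these are the directions of the symplectic reflection algebras \cite{EG}. For other symplectic $\pi$, deformations of this type were predicted in \cite{DE}.

\begin{theorem}\label{Dunkl}
Let $A_\hbar$ be any deformation of $A$ over $\CC[[\hbar]]$, and let $\pi$ be the untwisted component of its first-order term. There is a deformation $A_{\hbar,c}$ of $A$ over the formal power series in $\hbar$ and $c\in\mathcal C$ such that
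\begin{enumerate}
\item[(i)] $A_{\hbar,0}\simeq A_\hbar$;
\item[(ii)] the first-order term of $A_{0,c}$ is $\pi_c$;
\item[(iii)] $A_{0,c}$ is finite over its center, which is a flat deformation of $\cO(X)^G$.
\end{enumerate}
In particular, the class $\pi+\pi_c$ can be quantized for every invariant Poisson structure $\pi$ on $X$ and every $c\in\mathcal C$.
\end{theorem}

The proof needs two lemmas. In both we write \v{C}ech cochains with indices $i,j,k$, as for an open cover. The first lemma is Kaledin's twistor deformation \cite{Kal}, taken over a base ring; see also \cite{Hit}.

\begin{lemma}\label{twistor}
Let $\cO_R$ be a flat deformation of $\cO_Y$ with a Poisson bracket that reduces modulo $\fm$ to a bivector $\pi_Y$, not necessarily zero. Let $L$ be a line bundle on $Y$ with Chern class $c_1(L)\in H^1(Y,\Omega^1_Y)$. Then $\cO_R$ extends to a flat sheaf of Poisson algebras over $R[[t]]$ whose Kodaira--Spencer class in the direction $t$ is the contraction $\pi_Y^\sharp c_1(L)\in H^1(Y,T_Y)$.
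\end{lemma}

\begin{proof}
For an invertible function $f$ put $\xi_f=f^{-1}\{f,-\}$. This is a Poisson derivation, and $\xi_{ff'}=\xi_f+\xi_{f'}$. We look for Poisson automorphisms $\varphi_{ij}$ of $\cO_R[[t]]$, equal to the identity at $t=0$, and for invertible functions $f_{ij}$ such that
\begin{equation}\label{tw}
\varphi_{ij}\varphi_{jk}=\varphi_{ik}\,,\qquad f_{ij}\,\varphi_{ij}(f_{jk})=f_{ik}\,,\qquad \frac{d\varphi_{ij}}{dt}=\xi_{f_{ij}}\varphi_{ij}\,.
\end{equation}
Since $H^2(Y,\cO_Y)=0$, the transition functions of $L$ lift to a cocycle of $\cO_R^\times$. We take this cocycle as $f_{ij}$ at $t=0$.

Suppose that the first two equations hold modulo $t^l$ and the third modulo $t^{l-1}$. The third equation then defines Poisson automorphisms $\varphi_{ij}$ modulo $t^{l+1}$. Modulo $t^l$, the logarithmic derivative of $\varphi_{ij}\varphi_{jk}$ is
$$
\xi_{f_{ij}}+\varphi_{ij}\xi_{f_{jk}}\varphi_{ij}^{-1}=\xi_{f_{ij}\varphi_{ij}(f_{jk})}=\xi_{f_{ik}}\,.
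$$
So the first equation holds modulo $t^{l+1}$. The obstruction to solving the second equation modulo $t^{l+1}$ is a \v{C}ech $2$-cocycle of $\cO_R$. It is a coboundary, as one sees order by order in $\fm$ from $H^2(Y,\cO_Y)=0$. This solves (\ref{tw}), and the required sheaf is glued from $\cO_R[[t]]$ by the maps $\varphi_{ij}$.
\end{proof}

Let $\iota:H^1(Y,T_Y)\to HH^2(A,A)$ be the injective map obtained by applying Theorem \ref{main} to first-order deformations with zero bracket.

\begin{lemma}\label{divisor}
Let a bivector $\pi_Y$ on $Y$ coincide over the free locus with an invariant bivector $\pi$ on $X$. For every $c\in\mathcal C$ there is a divisor $D$ on $Y$ with complex coefficients such that $\iota(\pi_Y^\sharp c_1(D))=\pi_c$.
\end{lemma}

\begin{proof}
We begin with a formula for $\iota$. By Proposition \ref{props}(ii), $\iota(\kappa)$ is the class of the algebra $\End(P_\varepsilon)$, where $P_\varepsilon$ is the lift of $P$ to the commutative deformation with Kodaira--Spencer class $\kappa$. The bundle $P_\varepsilon$ is glued by maps $1+\varepsilon\nabla_{ij}$, where $\nabla_{ij}$ is a cocycle of first-order operators on $P$ whose symbols represent $\kappa$. Since $H^1(Y,\cE)=0$, we can write $[\nabla_{ij},a]=s_i(a)-s_j(a)$ for $a\in A$, with $s_i$ a linear map to sections of $\cE$. The operators $a+\varepsilon s_i(a)$ glue to endomorphisms of $P_\varepsilon$, so $\iota(\kappa)$ is represented by
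$$
(a,b)\mapsto as_i(b)-s_i(ab)+s_i(a)b\,.
$$
This shows that $\iota$ is $\cO(X)^G$-linear and commutes with base change to affine schemes \'etale over $U/G$. The module $H^1(Y,T_Y)$ is torsion, because $Y$ is affine over a nonempty principal open subset of $X/G$. Hence $\iota(\kappa)$ is purely twisted. Its twisted components are sections of line bundles on the varieties $\Sigma$, so they can be computed at general points.

Fix $\Sigma$ with $\pi_\Sigma\neq0$. Let $H$ be its pointwise stabilizer, and let $x\in\Sigma$ be a point with stabilizer $H$ and $\pi_\Sigma(x)\neq0$. The group $H$ preserves $\pi_\Sigma(x)$, so $H\subset SL(N)$, where $N$ is the normal plane at $x$. By Luna's slice theorem, $x$ has an $H$-stable affine neighborhood $X'$ with the following properties. The quotient $V'=X'/H$ is \'etale over both $U/G$ and $N/H\times\CC^{n-2}$. The base change of $X$ to $V'$ is $G\times_HX'$, and that of $N\times\CC^{n-2}$ is $X'$.

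Let $Y_H$ be the Hilbert scheme of $H$-clusters in $N$, that is, the minimal resolution of $N/H$. Clusters in $G\times_HX'$ are induced from clusters in $X'$. By Remark \ref{linear}, $Y'=Y\times_{U/G}V'$ is therefore the base change of $Y_H\times\CC^{n-2}$ to $V'$. Cutting by the characteristic function of $X'\subset G\times_HX'$ turns the base changes of $A$ and $P$ into $\cO(X')\rtimes H$ and the pullback of the tautological bundle of $Y_H$. Thus the components of $\iota$ along $\Sigma$ can be computed in this model.

Let $\omega$ denote a constant symplectic form on $N$ and also the induced symplectic form on $Y_H$. Let $E_1,\ldots,E_l$ be the exceptional curves of $Y_H$. By the McKay correspondence, $l$ is the number of nontrivial conjugacy classes of $H$. The intersection matrix of the curves is nondegenerate, so the classes $\kappa_\nu=\omega^{-1}c_1(E_\nu)\in H^1(Y_H,T_{Y_H})$ are linearly independent. The map $\iota$ for the orbifold $N/H$ is injective. Hence
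$$
\iota(\kappa_\nu)=\sum_{h\in H,\;h\neq1}\chi_\nu(h)\,\omega^{-1}h\,,
$$
where $\chi_1,\ldots,\chi_l$ is a basis of the class functions on $H\setminus\{1\}$.

On $X'$ write $\pi=f\omega^{-1}+\pi'$, where $f\in\cO(V')$ and each term of $\pi'$ contains a coordinate vector field of $\CC^{n-2}$. Then $\pi_\Sigma=f\omega^{-1}|_\Sigma$. The bivector $\pi_Y$ has the same decomposition on $Y'$, since it does over the free locus. The contraction of $\pi'$ with a class pulled back from $H^1(Y_H,\Omega^1_{Y_H})$ lies in $H^1(Y',\cO_{Y'})\otimes\CC^{n-2}=0$. Therefore, on $Y'$,
$$
\pi_Y^\sharp c_1(E_\nu)=f\kappa_\nu\,,\qquad\iota(\pi_Y^\sharp c_1(E_\nu))=\sum_{h\neq1}\chi_\nu(h)\,\pi_\Sigma\,h\,.
$$

It follows that there is exactly one complex combination of exceptional divisors of $Y'$ that yields $\pi_c$ over $V'$. The same is true after any further \'etale base change. By uniqueness, these local divisors agree on overlaps as $x$ varies. They descend, and after taking closures they give a divisor $D_\Sigma$ on $Y$ lying over the image of $\Sigma$ in $X/G$. The class $\iota(\pi_Y^\sharp c_1(D_\Sigma))$ has the same components as $\pi_c$ along $\Sigma$ and its translates. Its other components vanish, since $D_\Sigma$ is zero over the general points of the other strata. It remains to sum $D_\Sigma$ over the $G$-orbits of those $\Sigma$ for which $\pi_\Sigma\neq0$.
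\end{proof}

\begin{proof}[Proof of Theorem \ref{Dunkl}]
By Theorem \ref{main}, $A_\hbar$ corresponds to a Poisson deformation of $Y$ over $\CC[[\hbar]]$. Divide its bracket by $\hbar$. The result is again a Poisson bracket, and by Proposition \ref{props}(i) its reduction $\pi_Y$ coincides with $\pi$ over the free locus.

Apply Lemma \ref{divisor} to a basis of $\mathcal C$. This gives line bundles $L_1,\ldots,L_k$ on $Y$ and linear functions $t_\nu(c)$ such that
$$
\iota\Big(\sum_\nu t_\nu(c)\,\pi_Y^\sharp c_1(L_\nu)\Big)=\pi_c\,.
$$
Applying Lemma \ref{twistor} to $L_1,\ldots,L_k$ in turn, we get a sheaf of Poisson algebras over $\CC[[\hbar,t_1,\ldots,t_k]]$. Substitute $t_\nu=t_\nu(c)$ and multiply the bracket by $\hbar$. The outcome is a Poisson deformation of $Y$ that coincides with the original one at $c=0$ and has zero bracket at $\hbar=0$. Let $A_{\hbar,c}$ be the corresponding algebra. Claims (i) and (ii) follow from the naturality in Theorem \ref{main}, and (iii) from Proposition \ref{props}(ii).

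Finally, every invariant Poisson structure $\pi$ admits an invariant star-product, by Theorem \ref{formality} applied to the stack $[X/G]$. Take for $A_\hbar$ its crossed product with $G$, and restrict $A_{\hbar,c}$ to the line $(\hbar,\hbar c)$.
\end{proof}

\subsection{Some particular orbifolds}

\begin{example}
Let $S$ be a smooth connected affine variety, and let $\mathbb Z_2$ act on $X=\CC^2\times S$ by the sign change on $\CC^2$. Then $Y=T^\ast\mathbb P^1\times S$. For $c\in\cO(S)\hat\otimes\fm$, let $Y_c$ be glued from two copies of $\CC^2\times S$ by
\begin{equation}\label{glue}
z'=1/z\,,\qquad p'=-z^2p+c(s)z\,,\qquad s'=s\,.
\end{equation}
The Kodaira--Spencer map identifies $\cO(S)$ with $H^1(Y,T_Y)$. By induction on the order in $\fm$, every flat deformation of $Y$ is therefore of the form $Y_c$. Theorem \ref{main} now says that the deformations of $(\CC[x^1,x^2]\rtimes\mathbb Z_2)\otimes\cO(S)$ are classified by the following data, taken up to Poisson isomorphism: a function $c$, and a Poisson bracket in the variables $(z,p,s)$, with coefficients in $\fm$, that remains regular after the substitution (\ref{glue}).

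For instance, a bracket pulled back from $S$ is allowed exactly when $c$ is its Casimir function. The bracket $\{z,p\}=\hbar$ is allowed for all $c$. When $S$ is a point, it gives a two-parameter family with the same tangent plane as (\ref{Wigner}).
\end{example}

\begin{example}
Let $S$ be a smooth connected affine surface with a nonzero bivector, which may vanish along an arbitrary curve. Let the symmetric group $\mathfrak S_k$, $k\geq2$, act on $X=S^k$. The set $\cS$ is a single orbit, formed by the transpositions and their diagonals, and $\pi_\Sigma\neq0$. By Theorem \ref{Dunkl}, the wreath product of any quantization of $S$ with $\mathfrak S_k$ has a nontrivial one-parameter deformation. For symplectic surfaces compare \cite{EO}.
\end{example}

\begin{example}
Let $\mathbb Z_2\times\mathbb Z_2$ act on $\CC^2\times\CC^2$ by independent sign changes. This is the orbifold underlying four-dimensional higher spin gravity \cite[Sec. 6]{SS}. Here $Z$ is the origin and
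$$
Y=(T^\ast\mathbb P^1\times T^\ast\mathbb P^1)\setminus(\mathbb P^1\times\mathbb P^1)\,.
$$
All deformations of the skew group algebra come from Poisson deformations of this fourfold. For the standard bracket, the two reflection parameters correspond to the two exceptional divisors.

More generally, a one-parameter family of associative algebras gives rise to a minimal $A_\infty$-algebra, and hence to formally consistent field equations \cite{SS2}. Theorem \ref{Dunkl} supplies such families for every quantized Poisson orbifold on which some $\pi_\Sigma$ is nonzero, including those where $X/G$ has no crepant resolution.
\end{example}

\end{document}
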